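\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Orbit closures of quadratic differentials of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the infinitesimal variation of Hodge structure and Castelnuovo's uniform position argument, we prove that a $GL_2^+(\mathbb R)$-orbit closure of rank at least $h+3$ in a stratum of quadratic differentials of genus $h$ is a component of the stratum or a full locus of covers, whatever the number of poles. In genus one we extend this to primitive orbit closures of rank three in strata with a zero of even order.
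\end{abstract}

\maketitle

\section{Introduction}

Let $\cQ$ be a stratum of quadratic differentials with at most simple poles on smooth complex curves of genus $h$, and let $\cN\subset\cQ$ be the closure of a $GL_2^+(\bR)$-orbit. By \cite{EM}, \cite{EMM} and \cite{Fi2}, $\cN$ is an irreducible algebraic variety, given by real linear equations in period coordinates. Its \emph{rank} is half the dimension of the image of its tangent space in the absolute cohomology of the holonomy double cover.

To produce examples, take a stratum, possibly with marked points, and form the covers of a fixed topological type of all its members, branched only over the singularities and the marked points. We call $\cN$ \emph{trivial} if it is the closure of a connected family of this kind, degree one being allowed. We call $\cN$ \emph{primitive} if its general member is not a pull-back by a map of degree greater than one.

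Mirzakhani's conjecture, in its present form, predicts that every orbit closure of rank at least three is trivial (see \cite{AW}). For fixed $h$ the number of poles is arbitrary, and so is the rank of $\cQ$. Our aim is to bound the rank of a non-trivial orbit closure in terms of $h$ alone. We prove:

\begin{thm}\label{main}
Let $\cN$ be an orbit closure of rank $r$ in a stratum $\cQ$ of quadratic differentials of genus $h$. If $r\ge h+3$, then $\cN$ is trivial. This also holds for $h=1$ and $r=3$, provided that $\cN$ is primitive and $\cQ$ has a zero of even order.
\end{thm}

The conclusion fails in rank two already for $h=1$, as the gothic locus in $\cQ(1^3,-1^3)$ shows \cite{MMW}. Further examples of rank two are given in \cite{EMMW}, \cite{Lam} and \cite{Con}. Theorem \ref{main} settles the conjecture for large rank in each fixed genus. It does not prove the whole conjecture: apart from the case stated, the ranks $3\le r\le h+2$ remain open.

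The closest earlier result is the theorem of Apisa and Wright \cite{AW}, which extends \cite{MW}: an orbit closure of abelian differentials of genus $g$ is trivial if its rank is at least $g/2+1$. If $\cQ$ has $b$ singularities of odd order, this applies to the double covers when
\[
r\ge h+\frac b4+\frac12 ,
\]
a bound which grows with the number of poles. Apisa \cite{Ap} treated the hyperelliptic components, that is, the strata of genus zero with a single zero. The conjecture is also known for totally geodesic subvarieties \cite{Ji} and for the orbit closures called contractive in \cite{Con}. Yang \cite{Ya} bounds the rank in terms of the rel and the orders of the zeros. To our knowledge, no bound independent of the number of poles was known for arbitrary orbit closures in genus $h$.

Our method is the following. Write $(X,\omega)$ for the holonomy double cover of $(Y,q)\in\cN$. The tangent space of $\cN$ defines a Hodge substructure $V$ of the anti-invariant cohomology of $X$. We choose a general form $\eta\in V^{1,0}$, rather than $\omega$, and look at the deformations which keep its periods constant. They move the critical values of $\int\eta$, and the velocities form a vector space of dimension at least $r-1$. Since $V$ stays a Hodge substructure, the products of these velocities with $V^{1,0}$ span a space of dimension at most $r-1+h$. Castelnuovo's argument shows that such small growth forces $V$ to come from a quotient of $X$. This part of the proof applies to any family of double covers, and gives a result of independent interest.

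\begin{thm}\label{prym}
Let $X_s\to Y_s$, $s\in S$, be a family of double covers of smooth connected curves, with $Y_s$ of genus $h$. Let $V\subset H^1(X_s,\bR)^-$ be a subvariation of Hodge structure of dimension $2r$, with $r\ge3$. Assume that the period map of $V$ has generic rank at least $r+h+2$. Then, for general $s$, there are a double cover $X_0\to Y_0$ and a map $X_s\to X_0$, commuting with the involutions, such that $V$ is the pull-back of $H^1(X_0,\bR)^-$.
\end{thm}

Several ingredients have appeared before. The derivative of the period map was applied to orbit closures in \cite{MW}, and the map defined by a tautological linear system is used for totally geodesic subvarieties in \cite{Be} and \cite{Ji}. The bound involves $h$, and not the genus of $X$, for the parity reason that underlies Pirola's rigidity theorem for hyperelliptic curves \cite{Pi}. For $h=0$, Naranjo and Pirola \cite{NP} bounded the number of moduli of an $r$-dimensional isogeny factor by $2r-1$. Deformations of small rank, found by a dimension count among combinations of a few points, are used in \cite{MNP}.

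In Section 2 we reduce Theorem \ref{prym}, and the main step of Theorem \ref{main}, to a statement on critical values. This statement is proved in Section 3. Section 4 deals with the case $h=1$, $r=3$. In Section 5 we show that the relative periods are unconstrained, which completes the proof.

\section{Reduction to a problem on critical values}

Let $\pi:X\to Y$ vary in a family of double covers over a complex manifold $S$. We denote the involution by $\iota$ and the branch divisor by $B$. Then $H^0(X,K_X)^-=H^0(Y,A)$, where $\pi^*A=K_X$ and $2A\sim 2K_Y+B$.

Let $V\subset H^1(X,\bR)^-$ be a subvariation of Hodge structure of dimension $2r\ge6$. Put $F=V^{1,0}$, and let $W$ be the space of anti-invariant holomorphic forms orthogonal to $V$ under the cup product. Thus
\[
H^0(Y,A)=F\oplus W .
\]
The linear system $F$ defines a map $\varphi:Y\to\bP^{r-1}$. Let $n\ge r-1$ be the degree of its image, $Y_0$ the normalization of the image, and $\psi:Y\to Y_0$ the induced map. The ratios of forms in $F$ generate the field $\bC(Y_0)$.

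We replace $S$ by a small ball around a general point whenever needed. So we may assume that the base points of $F$ form disjoint sections with constant multiplicities. We may also assume that the maps $\psi$, and the normalized components of $X\times_{Y_0}X$, vary in smooth families of constant topological type.

Fix $s\in S$ and a general $\eta\in F$. Its divisor on $Y$ is
\[
D_0+D,\qquad D=D_1+\dots+D_n,\qquad D_i=\psi^{-1}(y_i),
\]
where $D_0$ is the base divisor and $y_1,\dots,y_n$ is a general hyperplane section of $\varphi(Y)$. The map $X\to Y_0$ is \'etale over the points $y_i$. We call $D_1,\dots,D_n$ the \emph{blocks}, and we put $\tilde D=\pi^{-1}(D)$.

Let $\cF\to S$ be the total space of the bundle $F$. A tangent vector to $\cF$ at $(s,\eta)$ is represented by a family $(X_\epsilon,\eta_\epsilon)$. We call it \emph{isoperiodic} if the derivative of $[\eta_\epsilon]\in H^1(X,\bC)$ vanishes at $\epsilon=0$. For such a vector consider the multivalued primitive
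\[
H(x,\epsilon)=\frac12\int_{\iota x}^x\eta_\epsilon .
\]
Its branches differ by half-periods, so its differential on the total space of the family is single-valued along $X$. Let $\delta$ be the meromorphic vector field along $X$ which lifts $\partial_\epsilon$ and kills $H$. In local coordinates $(t,\epsilon)$, with a dot for $\partial_\epsilon$ at $\epsilon=0$,
\begin{equation}\label{lift}
\delta=\partial_\epsilon-\frac{\dot H}{H_t}\,\partial_t .
\end{equation}
For $x\in\tilde D$, the number $c_x=\dot H(x)$ is the velocity of the critical value of $H$ at $x$, and $c_{\iota x}=-c_x$. We denote by $C$ the vector space of the odd functions $c$ on $\tilde D$ obtained from isoperiodic vectors.

Extend $\eta'\in F$ to a section $\eta'_\epsilon$ of $F$, with primitive $H'$ defined as above. Put
\begin{equation}\label{var}
\delta\eta'=d(\delta H'),\qquad\text{where}\qquad \delta H'=\dot H'-\dot H\,\frac{\eta'}{\eta}.
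\end{equation}

\begin{lem}\label{rauch}
The meromorphic form $\delta\eta'$ has the following properties.
\begin{enumerate}
\item[a)] It has no residues, its class lies in $V_\bC$, and $\delta\eta'=\delta(\eta'/\eta)\,\eta$.
\item[b)] Its primitive is holomorphic outside $\tilde D$, and has the polar part of $-c_x\eta'/\eta$ at $x\in\tilde D$.
\item[c)] For every holomorphic form $\alpha$, up to a universal non-zero constant,
\[
[\delta\eta']\cup[\alpha]=\sum_{x\in\tilde D}c_x\Res_x\frac{\eta'\alpha}{\eta}.
\]
In particular the sum vanishes if $\alpha\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
The form is locally exact, and its periods are the derivatives of those of $\eta'_\epsilon$. Since $V$ is constant, its class lies in $V_\bC$. In the coordinates $(H,\epsilon)$ we have $\delta=\partial_\epsilon$, which gives the formula in a). Part b) follows from (\ref{var}), because $\eta'/\eta$ is regular at the base points of $F$. Part c), which is Rauch's formula, follows from b) by the reciprocity law for differentials of the first and second kind.
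\end{proof}

We say that $V$ is \emph{of Prym type} if there is a double cover $X_0\to Y_0$ and a lift $X\to X_0$ of $\psi$, commuting with the involutions, such that $V$ is the pull-back of $H^1(X_0,\bR)^-$. In Section 3 we prove:

\begin{prop}\label{key}
Assume that the period map of $V$ is not constant and that $\dim C\ge h+2$ for general $(s,\eta)$. Then $V$ is of Prym type.
\end{prop}

\begin{proof}[Proof of Theorem \ref{prym}]
Let $\Theta\subset\Sym^2F^*$ be the image of the derivative of the period map, and let $\Theta_\eta$ be the subspace of the forms having $\eta$ in their kernel. A tangent vector to $S$ lifts to an isoperiodic vector exactly when its image lies in $\Theta_\eta$. By Lemma \ref{rauch} c) there is therefore a surjection
\begin{equation}\label{theta}
\theta:C\longrightarrow\Theta_\eta,\qquad \theta(c)(\eta',\eta'')=\sum_{x\in\tilde D}c_x\Res_x\frac{\eta'\eta''}{\eta}.
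\end{equation}
Hence $\dim C\ge\dim\Theta-r\ge h+2$, and Proposition \ref{key} applies.
\end{proof}

Now let $\cN$ be as in Theorem \ref{main}. Since $r>h$, its members $(Y,q)$ are not squares, so the holonomy double covers $(X,\omega)$ are connected. They form an orbit closure of abelian differentials. Let $S$ be a small ball in it, and let $Z\subset X$ be the set of zeros of $\omega$. The class of $\omega$ identifies $S$ with an open subset of a linear subspace
\[
T\subset H^1(X,Z;\bC)^- ,
\]
defined over $\bR$. We write $V_\bC$ for the image of $T$ in $H^1(X,\bC)$. We need two theorems of Filip.
\begin{enumerate}
\item[(F1)] $V$ is a subvariation of Hodge structure \cite{Fi1}.
\item[(F2)] For every $\eta\in F=V^{1,0}$, the class of $\eta$ in $H^1(X,Z;\bC)$ lies in $T$.
\end{enumerate}
The second is the splitting theorem of \cite[\S4]{Fi2}. It says that the lift of $V_\bC$ to relative cohomology given by $T$, taken modulo the purely relative classes in $T$, respects the Hodge filtration.

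The period map of $V$ is not constant, since $[\omega]$ moves in an open subset of $V_\bC$. By (F2) the relative periods define a map $\cF\to T$. Let $\cK$ be the kernel of its differential at $(s,\eta)$. It consists of isoperiodic vectors.

\begin{lem}\label{many}
We have $\dim\cK\ge r$, and the kernel of $\cK\to C$ has dimension at most one. In particular $\dim C\ge r-1$.
\end{lem}

\begin{proof}
The first claim holds because $\dim\cF=\dim T+r$. Take a vector of $\cK$ and a point $p\in Z$, and choose the coordinate $t$ so that the corresponding zero of $\omega_\epsilon$ is $t=0$. The form $\eta_\epsilon$ vanishes there to a constant order $k\ge0$, the base multiplicity of $F$. The relative periods of $\eta_\epsilon$ are stationary, so $\dot H(p)=0$, and hence $\dot H=O(t^{k+1})$. By (\ref{lift}), $\delta$ is holomorphic at $p$ and tangent to the section $t=0$.

Assume moreover that $c=0$. All the base points of $F$ lie in $Z$, since $\omega\in F$. So $\delta$ is holomorphic everywhere, and it trivializes the pointed curve $(X,Z)$ to first order. A form is determined by its divisor up to a scalar. Thus our vector projects to a multiple of $[\omega]$ in $T_sS=T$. Finally $\cK\to T_sS$ is injective, because a non-zero vertical vector changes the class of $\eta$.
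\end{proof}

So Proposition \ref{key} shows that $V$ is of Prym type when $r\ge h+3$.

\section{Critical values in uniform position}

In this section we prove Proposition \ref{key}. Let $P$ be the space of odd polar parts of order at most one supported on $\tilde D$. The residue pairing identifies it with the dual of $H^0(A|_D)$. Let $U\subset P$ be the span of the polar parts of
\[
c\cdot\eta'/\eta,\qquad c\in C,\quad \eta'\in F .
\]

\begin{lem}\label{upper}
The space $U$ is contained in the annihilator $W^\perp\subset P$ of $W$, and
\[
\dim W^\perp\le r-1+h^1(Y,\mathcal O(D_0))\le r-1+h .
\]
\end{lem}

\begin{proof}
The inclusion is Lemma \ref{rauch} c). Since $A(-D)=\mathcal O(D_0)$, the cokernel of the restriction $H^0(A)\to H^0(A|_D)$ injects into $H^1(\mathcal O(D_0))$. The image of $F$ has dimension at most $r-1$. So the image of $W$ has codimension at most $r-1+h^1(\mathcal O(D_0))$.
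\end{proof}

For the lower bound we use the uniform position theorem \cite[Ch.~III, \S1]{ACGH}. It says that, as $\eta$ varies, the monodromy acts on $y_1,\dots,y_n$ as the full symmetric group, and that any $r-1$ of these points are linearly independent.

Keep $s$ fixed. The tuples $(\eta,y_1,\dots,y_n)$ form a connected manifold, and outside a proper analytic subset $C$ is a holomorphic vector bundle on it. So, for general $\eta$, the dimension of the projection of $C$ to a union of $j$ blocks depends only on $j$. Consider the elements of $C$ which vanish on the first $j-1$ blocks, and let $a_j$ be the dimension of their image in the $j$-th block. These numbers do not depend on the order of the blocks. Hence
\[
a_1\ge a_2\ge\dots\ge a_n,\qquad \sum_j a_j=\dim C .
\]

\begin{lem}\label{lower}
We have
\[
\dim U\ \ge\ (r-2)a_1+\sum_{j=1}^{n-r+2}a_j\ =\ \dim C+\sum_{j=n-r+3}^{n}(a_1-a_j).
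\]
\end{lem}

\begin{proof}
Fix $j$ and put $k=\max(1,j-r+2)$. The points $y_k,\dots,y_j$ are at most $r-1$ in number, so they are independent. Choose $\eta'\in F$ vanishing at $y_k,\dots,y_{j-1}$ and not at $y_j$. Multiply $\eta'/\eta$ by the elements of $C$ which vanish on the first $k-1$ blocks. We obtain elements of $U$ which vanish on the first $j-1$ blocks, and whose image in the $j$-th block has dimension $a_k$. Now add over $j$.
\end{proof}

Assume that $\dim C\ge h+2$. By the two lemmas, the $r-2$ non-negative integers $a_1-a_j$, $j\ge n-r+3$, have sum at most $r-3$. So the smallest of them is zero:
\begin{equation}\label{flat}
a_1=\dots=a_{n-r+3}>0 .
\end{equation}
From now on we use only (\ref{flat}) and the fact that the period map is not constant.

Let $\Gamma$ be a normalized component of $X\times_{Y_0}X$, with projections $p_1,p_2$ to $X$. The meromorphic function
\[
\lambda_\Gamma=p_2^*\eta'/p_1^*\eta'
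\]
does not depend on the choice of the non-zero form $\eta'\in F$.

\begin{lem}\label{constant}
If (\ref{flat}) holds, then every $\lambda_\Gamma$ is constant.
\end{lem}

\begin{proof}
A non-constant $\lambda_\Gamma$ has finitely many critical points. As $\eta$ is general, none of them lies over a point $y_i$.

Since $a_{n-r+3}>0$, there is a non-zero $c\in C$ supported on $r-2$ blocks. Let $\delta$ be a corresponding vector field. Choose $\eta_1\in F$, independent of $\eta$, vanishing on these blocks. By Lemma \ref{rauch} the form $\delta\eta_1$ is holomorphic and its class lies in $V_\bC$, so it belongs to $F$. After changing the extension of $\eta_1$ to a section of $F$, we may assume that $\delta\eta_1=0$. Then $\delta f=0$, where $f=\eta_1/\eta$.

The function $f$ is not constant, so a lift of $\partial_\epsilon$ is determined by the condition of killing $f$. Since $f$ comes from the family of curves $Y_0$, so does $\delta$. It follows that
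\begin{equation}\label{down}
\delta\eta'=\delta(\eta'/\eta)\,\eta\ \in\ \bC(Y_0)\cdot\eta\qquad\text{for all }\eta'\in F .
\end{equation}

Let $y=y_i$ be a point over which $c$ is not identically zero, and let $\eta_2\in F$ be a form not vanishing at $y$. By (\ref{down}), $\delta\eta_2=g\,\eta_2$ with $g\in\bC(Y_0)$. By Lemma \ref{rauch} b), $g$ has a pole of order exactly two at $y$. In a local coordinate $t$ centred at $y$, write
\[
g=g_0\,(t^{-2}+g_1t^{-1}+\cdots),\qquad g_0\neq0 .
\]
At each point $x\in X$ over $y$ write $\eta_2=k_x(t)\,dt$. Since $\delta\eta_2$ has no residue at $x$, we get $k_x'(0)/k_x(0)=-g_1$. This number does not depend on $x$. So every point of $\Gamma$ over $y$ is critical for $\lambda_\Gamma$, and $\lambda_\Gamma$ must be constant.
\end{proof}

\begin{lem}\label{descent}
Assume that the period map of $V$ is not constant and that, for general $s$, every $\lambda_\Gamma$ is constant. Then $\psi$ lifts to a map of double covers $X\to X_0$, and every form in $F$ is the pull-back of an anti-invariant holomorphic form on $X_0$.
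\end{lem}

\begin{proof}
The maps $p_1$ and $p_2$ have the same degree, so comparing areas gives $|\lambda_\Gamma|=1$. As $\lambda_\Gamma$ is holomorphic in $s$, it does not depend on $s$. We have $p_2^*=\lambda_\Gamma\,p_1^*$ on $F$ and $p_2^*=\bar\lambda_\Gamma\,p_1^*$ on $\bar F$. If $\lambda_\Gamma$ were not real, $F$ would be the kernel of the constant map $p_2^*-\lambda_\Gamma\,p_1^*$ on $V_\bC$, and the period map would be constant. Hence $\lambda_\Gamma=\pm1$.

Let $t\in\bC(Y_0)$ be non-constant. We have shown that the square of $\eta/dt\in\bC(X)$ belongs to $\bC(Y_0)$. Since $\iota$ changes the sign of $\eta/dt$, this function generates a quadratic extension $\bC(X_0)$ of $\bC(Y_0)$ inside $\bC(X)$. The forms of $F$ come from $X_0$, and they are holomorphic there because their pull-backs are.
\end{proof}

We can now finish the proof of Proposition \ref{key}. By Lemmas \ref{constant} and \ref{descent}, $V$ is the pull-back of a subvariation of $H^1(X_0,\bR)^-$. Replace $X\to Y$ by $X_0\to Y_0$. The isoperiodic vectors and the velocities of the critical values are unchanged, and so are the numbers $a_j$.

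Each block is now a single point, so $\dim P=n$ and $a_1=1$. By (\ref{flat}) and Lemma \ref{lower}, $\dim U\ge n$. Hence $U=P$, and every form of $W$ vanishes on $D$. As $D$ is a general hyperplane section, $W=0$. This means that $V=H^1(X_0,\bR)^-$. \qed

\section{Genus one, rank three}

In this section $h=1$, $r=3$, $\cN$ is primitive, and $q$ has a zero of even order. We prove that $V$ is again of Prym type. By Section 3 it is enough to show (\ref{flat}), which now reads $a_n=a_1>0$.

Assume that it fails. By Lemmas \ref{many}, \ref{upper} and \ref{lower},
\[
3\ \le\ \dim C+a_1-a_n\ \le\ \dim U\ \le\ 2+h^1(\mathcal O(D_0))\ \le\ 3 .
\]
So $\dim C=2$, $D_0=0$ and $U=W^\perp$. Moreover $(a_j)=(1,1,0,\dots,0)$ with $n\ge3$. In particular no non-zero element of $C$ is supported on a single block.

Let $\beta$ be a non-zero holomorphic form on $Y$, which we also regard as a form on $X$. The odd function $\beta/\eta$ has simple poles along $\tilde D$ and no others. By the residue theorem its polar part annihilates $H^0(A)$, so it belongs to $U$. It spans the annihilator of $H^0(A)$ in $P$, since $h^1(\mathcal O_Y)=1$.

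\begin{lem}\label{birational}
Under these assumptions $\varphi$ is birational onto its image.
\end{lem}

\begin{proof}
Put $E=F/\bC\eta$. The product map $C\otimes E\to U$ is onto, so its kernel is spanned by one tensor $\tau$. A non-zero element of $E$ vanishes on at most one block, so $\tau$ has rank two. Let $\tau'$ be a tensor which maps to the polar part of $\beta/\eta$. The tensors whose image annihilates $F$ are those whose image annihilates $H^0(A)$, so they form the plane $\langle\tau,\tau'\rangle$. It follows that the map $\theta$ of (\ref{theta}) is injective. Indeed, if $\theta(c)=0$ with $c\ne0$, this plane would be $c\otimes E$ and $\tau$ would have rank one.

Since $\dim\Theta\le3+\dim C=5$, there is a non-zero $Q\in\Sym^2F$ which annihilates $\Theta$. It defines a conic in $\bP^2$ which does not depend on $\eta$. For general $\eta$ its image $\bar Q\in\Sym^2E$ is not zero, and $\theta(C)$ is the annihilator of $\bar Q$.

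Regard $\tau$ and $\tau'$ as maps $E^*\to C$. Let $e\in E^*$ be non-zero, with kernel spanned by $\eta'$. Then $\tau e\wedge\tau'e=0$ if and only if $\langle\tau,\tau'\rangle$ contains a tensor $c\otimes\eta'$ with $c\ne0$. This happens if and only if $e^2\in\theta(C)$, that is, $\bar Q(e)=0$. Hence the binary quadratic forms $\tau e\wedge\tau'e$ and $\bar Q(e)$ are non-zero multiples of each other.

Choose vector fields $\delta_1,\delta_2$ giving a basis of $C$, and forms $\eta_1,\eta_2$ giving a basis of $E$. Put $f_j=\eta_j/\eta$. By Lemma \ref{rauch}, the forms
\[
\sum\tau^{ij}\delta_i\eta_j,\qquad \sum\tau'^{ij}\delta_i\eta_j+d(\beta/\eta)
\]
are holomorphic, and therefore lie in $F$. Dividing by $\eta$, we get
\begin{equation}\label{two}
\sum\tau^{ij}\delta_if_j\in\bC(Y_0),\qquad \sum\tau'^{ij}\delta_if_j+\Psi_\eta\in\bC(Y_0),\qquad\text{where }\Psi_\eta=\frac{d(\beta/\eta)}{\eta}.
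\end{equation}

Let $y\in Y_0$ be a general point, with local coordinate $t$, and let $x,x'\in X$ lie over it. For a function $g$ on $X$, let $\Delta g$ be the difference of its germs at $x$ and $x'$, as functions of $t$. Assume that $\eta$ does not vanish at $y$. The germs of $\delta_i$ at $x$ and $x'$ differ by a holomorphic vector field $u_i\partial_t$. Writing $f_j'=df_j/dt$, we obtain from (\ref{two})
\[
\sum\tau^{ij}u_if_j'=0,\qquad \sum\tau'^{ij}u_if_j'=-\Delta\Psi_\eta .
\]
The vector $\tau f'$ does not vanish at $y$, since $\tau$ is invertible. By the first equation $(u_1,u_2)$ is a holomorphic multiple of $((\tau f')_2,-(\tau f')_1)$. Substituting in the second, we find that
\begin{equation}\label{divides}
\bar Q(f')\ \text{ divides the germ }\ \Delta\Psi_\eta .
\end{equation}

Note that $\bar Q(f')$ vanishes at $y$ exactly when the line $\eta=0$ meets the tangent line to $\varphi(Y)$ at $y$ in a point of the conic. The points where this tangent line meets the conic move with $y$. So a general line through such a point is general enough for (\ref{divides}) to hold.

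Fix a non-zero $\ell\in F$, and write $\eta=\sigma\ell$ and $\mu=\beta/\ell$. Then
\[
\sigma^3\Delta\Psi_\eta=\sigma G_1-\sigma'G_2,\qquad G_1=\Delta(d\mu/\ell),\quad G_2=\Delta(\mu\,dt/\ell).
\]
We claim that $G_1=G_2=0$.

Case 1: the conic is reduced. Since $n\ge3$, a general tangent line meets it in two distinct points. The linear form $\eta\mapsto(\sigma G_1-\sigma'G_2)(y)$ then vanishes on two distinct planes of $F$, so it is zero. The functionals $\sigma(y)$ and $\sigma'(y)$ are independent, and the claim follows.

Case 2: the conic is a double line. Choose $\ell$ with $Q=\ell^2$. Then (\ref{divides}) says that $\sigma'^2$ divides $\sigma G_1-\sigma'G_2$. Taking $\sigma'(y)=0$ gives $G_1(y)=0$. As $y$ is general, $G_1=0$, and then the divisibility gives $G_2(y)=0$.

Finally write $\ell=k\,dt$ and $\nu=\mu/k$ near $x$ and near $x'$. The equality $G_2=0$ says that $\nu$ is the same on the two sheets. Since $d\mu/\ell=\nu'+\nu k'/k$, the equality $G_1=0$ says that $k'/k$ is also the same. So every $\lambda_\Gamma$ is constant. By Lemma \ref{descent}, $q$ is a pull-back from $Y_0$. As $\cN$ is primitive, $\psi$ is an isomorphism.
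\end{proof}

We now use the zero of even order. By Lemma \ref{many}, $\dim\cK=3$ and $\cK\to C$ is onto. In particular the differential of $\cF\to T$ is surjective.

Take the fields $\delta_1,\delta_2$ above from vectors of $\cK$. They are tangent to the sections given by $Z$, so the relative class of $\delta_i\eta_j$ is the derivative of that of $\eta_j$. By (F2) it lies in $T$. We have seen that $\sum\tau'^{ij}\delta_i\eta_j+d(\beta/\eta)$ belongs to $F$. So, by (F2) again, $T$ contains the purely relative class defined by the function $(\beta/\eta)|_Z$.

Hence there is an isoperiodic vector with $\dot H(p)=(\beta/\eta)(p)$ for all $p\in Z$. Subtracting a vector of $\cK$, we may assume that $c=0$. Since $F$ has no base points, the field $\delta$ is then holomorphic, and it trivializes $X\to Y$ to first order. In this trivialization the singularities of $q$ of odd order stay fixed. A zero $p$ of even order $\kappa_p$ moves with a velocity $\dot p$ given by
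\begin{equation}\label{moves}
\beta(\dot p)=(\beta/\eta)(p)\,\dot H(p)=(\beta/\eta)^2(p)\neq0 .
\end{equation}
The divisor of $q$ stays canonical, so Abel's theorem gives
\[
\sum_{p\text{ of even order}}\kappa_p\,(\beta/\eta)^2(p)=0 .
\]

This holds for general $\eta\in F$. As functions of $\eta$, terms with distinct images $\varphi(p)$ are linearly independent. Therefore every zero of even order has the same image under $\varphi$ as some other point of $Y$. By Lemma \ref{birational} only finitely many points of $Y$ have this property.

After shrinking $S$, this is true for all $s$, and the map from $S$ to the Teichm\"uller space of $X$ has constant rank. Along its fibres $X$, $F$ and $\varphi$ are constant, so the zeros of even order do not move. But the vector constructed above is tangent to such a fibre. This contradicts (\ref{moves}). So (\ref{flat}) holds, and $V$ is of Prym type.

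\section{End of the proof}

In both cases of Theorem \ref{main} we now know that $V$ is of Prym type, and that $r\ge h+2$. For $s\in S$ we have $q=\psi^*q_0$, where $q_0$ is a quadratic differential on $Y_0$ with holonomy double cover $(X_0,\omega_0)$. It has at most simple poles, because $\omega_0$ is holomorphic. It remains to show that $(Y_0,q_0)$ and the branch values of $\psi$ move freely.

Let $h_0\le h$ be the genus of $Y_0$ and let $B_0$ be the branch divisor of $X_0\to Y_0$. Let $\Sigma$ be the set of the points outside $B_0$ which are zeros of $q_0$ or branch values of $\psi$, and put $z=|\Sigma|$. We regard $(Y_0,q_0)$ as a point of a stratum $\cQ_0$ in which the points of $\Sigma$ are marked. Let $Z_0\subset X_0$ be the preimage of $B_0\cup\Sigma$. Local coordinates on $\cQ_0$ are given by $H^1(X_0,Z_0;\bC)^-$, which has dimension $2r+z$.

The map $X\to X_0$ sends $Z$ into $Z_0$, and the image of $Z$ contains every point over $\Sigma$. So the pull-back
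\[
H^1(X_0,Z_0;\bC)^-\longrightarrow H^1(X,Z;\bC)^-
\]
is injective. It sends $[\omega_0]$ to $[\omega]$. Hence $T$ is the image of a subspace $T_0$, and $S$ is identified with an open subset of $T_0$. By (F2), $T_0$ contains the relative classes of all the forms in $F=H^0(X_0,K_{X_0})^-$.

\begin{prop}\label{rel}
We have $T_0=H^1(X_0,Z_0;\bC)^-$.
\end{prop}

\begin{proof}
Assume that $T_0$ has codimension $k>0$. Let $N$ be its annihilator in the dual space $H^1(X_0\setminus Z_0,\bC)^-$. The annihilator of $F$ consists of the classes of the anti-invariant forms with at most simple poles on $Z_0$. Since $F\subset T_0$, we can regard $N$ as a $k$-dimensional space of such forms. They are regular over $B_0$, being anti-invariant. So multiplication gives a map
\[
F\otimes N\longrightarrow H^0(Y_0,2K_{Y_0}+B_0+\Sigma).
\]
The product of two non-zero forms is not zero. By Hopf's lemma \cite[Ch.~III, \S1]{ACGH}, the image has dimension at least $r+k-1$.

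The target is the cotangent space of the moduli space of pointed curves at $(Y_0,B_0\cup\Sigma)$. Since $r=h_0-1+|B_0|/2$, its dimension is
\[
3h_0-3+|B_0|+z=2r+h_0-1+z .
\]
For $v\in T_0$ let $\xi_v$ be the Kodaira--Spencer class of the pointed curve. The kernel of $v\mapsto\xi_v$ is spanned by $[\omega_0]$, because $q_0$ is determined by its divisor up to a scalar. So the classes $\xi_v$ form a space of dimension $2r+z-k-1$, and their annihilator has dimension $h_0+k$.

The derivative of the Hodge filtration on relative cohomology is the cup product with $\xi_v$. So for $\eta\in F$ and $\alpha\in N$ the number $\xi_v(\eta\alpha)$ is, up to a non-zero constant, the pairing of $\alpha$ with the derivative of $[\eta]$ along $v$. This derivative lies in $T_0$, hence $\xi_v(\eta\alpha)=0$. We conclude that
\[
r+k-1\le h_0+k ,
\]
which contradicts $r\ge h+2$.
\end{proof}

Thus $S$ is identified with an open subset of $\cQ_0$. The covers of the topological type of $\psi$ form a finite unramified cover of a component of $\cQ_0$. Take the connected component of this space which contains our family. Its image in $\cQ$ is irreducible, has the same dimension as $\cN$, and contains an open subset of $\cN$. So its closure is $\cN$, and Theorem \ref{main} is proved. \qed

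\vskip 3mm
The linear equations of a trivial orbit closure are defined over $\mathbb Q$. We therefore obtain:

\begin{cor}
Let $\cN$ be an orbit closure in a stratum of quadratic differentials of genus $h$. Assume that $\cN$ is primitive and is not a component of the stratum, or that its field of definition is not $\mathbb Q$. Then its rank is at most $h+2$.
\end{cor}

The first case of Mirzakhani's conjecture which this method leaves open is that of a primitive orbit closure of rank three in a stratum of genus one whose singularities all have odd order.

\end{document}
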